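\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IM}{\mathbb{M}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\CAR}{\IM_{2^\infty}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inn}{Inn}

\title[Strong proximality, rapid decay, and selflessness]
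{Strong proximality, rapid decay, and selflessness for group C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the reduced $\Cs$-algebra of every nontrivial countable
$\Cs$-simple group becomes completely selfless after tensoring with the CAR
algebra. Hence, with no exactness assumption, it has a unique quasitrace, and
it is selfless as soon as its Cuntz semigroup is almost unperforated. We
remove the tensor factor in two cases. First, a group is completely
$\Cs$-selfless if it has a topologically free boundary with local
north--south dynamics, which extends Ozawa's theorem on extreme boundaries.
Second, every nontrivial finitely generated group with the rapid decay
property and trivial amenable radical is $\Cs$-selfless.
\end{abstract}
\maketitle

\section{Introduction}
Throughout the paper, $\Ga$ is a nontrivial countable discrete group. It is
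said to be \emph{$\Cs$-selfless} if $\Cs_\lambda(\Ga)$ is selfless in the
sense of Robert (\cite{robert}), that is, if the diagonal embedding of
$\Cs_\lambda(\Ga)$ into an ultrapower extends to a trace-preserving embedding
of $\Cs_\lambda(\Ga*\IZ)$. Such a group is $\Cs$-simple, and Problem XCI in
\cite{stw} asks for the converse. Following the work of Amrutam, Gao,
Kunnawalkam Elayavalli, and Patchell (\cite{agkep}), Ozawa (\cite{ozawa})
proved that an infinite group with a topologically free extreme boundary is
$\Cs$-selfless. It is in fact \emph{completely} $\Cs$-selfless, meaning that
the embedding remains continuous after taking the minimal tensor product with
any $\Cs$-algebra. He obtained the same conclusion from a combinatorial
property $\mathrm{P}_{\mathrm{PHP}}$. The problem has since been solved for
linear groups (\cite{vigdorovich}), for lattices in affine buildings
(\cite{llv}), for Thompson's groups (\cite{arimoto}, \cite{bg}), and for free
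Burnside groups of large odd exponent (\cite{cascioli}), among others. See
\cite{bell} for a recent account.

By Kalantar and Kennedy's theorem (\cite{kk}), $\Ga$ is $\Cs$-simple exactly
when it has a topologically free \emph{boundary}, i.e., a topologically free,
minimal, and strongly proximal action on a compact Hausdorff space. The
problem is thus to replace extreme proximality with strong proximality in
Ozawa's theorem. In this paper, we do so for all groups at the price of a
tensor factor, and we remove that factor for two classes of groups. We write
$\CAR$ for the CAR algebra and $\cZ$ for the Jiang--Su algebra.

\begin{thm}\label{thm:all}
The following are equivalent.
\begin{enumerate}
\item $\Ga$ is $\Cs$-simple.
\item $\CAR\otimes\Cs_\lambda(\Ga)$ is completely selfless.
\item $\cZ\otimes\Cs_\lambda(\Ga)$ is selfless.
\end{enumerate}
If these hold, then the canonical trace is the only normalized $2$-quasitrace
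on $\Cs_\lambda(\Ga)$, and $\Ga$ is $\Cs$-selfless if and only if the Cuntz
semigroup of $\Cs_\lambda(\Ga)$ is almost unperforated.
\end{thm}

For exact groups, (1)$\Rightarrow$(3) is contained in Theorem~3 in
\cite{ozawa}, and uniqueness of the quasitrace follows from Haagerup's
theorem (\cite{haagerup1}). Outside the exact setting, quasitraces need not
be traces (\cite{openai}), and already for Thompson's group $F$ a separate
argument was needed (\cite{bg}). Note also that $\CAR$ itself is not
completely selfless (Section~6 in \cite{ozawa}).

The first way to remove the tensor factor is a local form of Ozawa's
axial sequences.

\begin{defn}
Let $X$ be a $\Ga$-boundary. A net $(z_j)_j$ in $\Ga$ is \emph{locally
axial} if there are points $z_\pm\in X$ and non-empty open subsets
$O_\pm\subset X$ such that for all neighborhoods $V_\pm$ of $z_\pm$ one
eventually has $z_jO_+\subset V_+$ and $z_j^{-1}O_-\subset V_-$.
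\end{defn}

The sets $O_\pm$ may be as small as one likes, and nothing is asked outside
them. For example, the powers of any element that has an attracting fixed
point and a repelling fixed point form a locally axial sequence.

\begin{thm}\label{thm:local}
If $\Ga$ has a topologically free boundary that admits a locally axial net,
then $\Ga$ is completely $\Cs$-selfless.
\end{thm}

An infinite extreme boundary $X$ is strongly proximal (\cite{glasner}). It
admits a locally axial net: fix distinct points $z_\pm$, and choose for each
pair of open neighborhoods $V_\pm$ an element that maps $X\setminus V_-$ into
$V_+$. Hence Theorem~\ref{thm:local} contains the selflessness assertion of
Theorem~1 in \cite{ozawa} and its complete version. It also applies to any
countable group of real analytic diffeomorphisms of a closed connected
manifold that acts minimally and strongly proximally and has an element with
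a sink and a source. Property $\mathrm{P}_{\mathrm{PHP}}$ calls for $N$
elements whose exceptional sets overlap at most $\ve N^{1/2}$ times. The
hypothesis of Theorem~\ref{thm:local} provides us only with the bound
$N^\theta$ for some $\theta<1$, and we do not know whether it implies
$\mathrm{P}_{\mathrm{PHP}}$.

The second way makes no dynamical assumption beyond $\Cs$-simplicity.

\begin{thm}\label{thm:rd}
If $\Ga$ is $\Cs$-simple and its finitely generated subgroups have the rapid
decay property, then $\Ga$ is $\Cs$-selfless. In particular, a nontrivial
finitely generated group with the rapid decay property is $\Cs$-selfless if
and only if its amenable radical is trivial.
\end{thm}

The second assertion follows from the first and the theorem of Barnett,
Gondek, and Kalantar (\cite{bgk}) that a finitely generated group with the
rapid decay property and trivial amenable radical is $\Cs$-simple. In
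\cite{agkep} and \cite{af}, rapid decay is combined with a quantitative form
of mixed-identity-freeness that comes from hyperbolic geometry.
Theorem~\ref{thm:rd} shows that no such input is needed.

We do not settle Problem XCI in general. By Theorem~\ref{thm:all}, what
remains of it is precisely almost unperforation.

The proofs of Theorems~\ref{thm:all} and \ref{thm:local} rest on Ozawa's
criterion (Theorem~\ref{thm:ozawa} below) and follow his use of the
Haagerup--Pisier decomposition (\cite{hp}). We get past the exponent $1/2$ by
using matrix coefficients with the restricted isometry property of compressed
sensing (\cite{ct}, \cite{bddw}). The idea of attaching a random frame to the
edges of a Cayley graph is not claimed as ours; we recall it from recent work
on Dixmier's unitarizability problem, for which we have no precise reference.
For Theorem~\ref{thm:rd}, we compare a Gaussian element of the group algebra
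with its free model, in the spirit of \cite{ht} and \cite{bbvh}, and pass
from moments to norms by rapid decay, as in \cite{lm} and \cite{agkep}. The
main new step there is Proposition~\ref{prop:crossing}.

\subsection*{Notations}
We put $A:=\Cs_\lambda(\Ga)\subset\IB(\ell_2\Ga)$ and regard $\Ga$ as a
subset of $A$. The vector state of $\delta_1$ is denoted by $\omega$ and its
restriction to $A$ by $\tau$. Tensor products are minimal, and those in
Theorem~\ref{thm:all} carry the product trace. We write $P^\perp:=1-P$ for a
projection $P$, and $\cU$ for a free ultrafilter on $\IN$. Whenever a
$\Ga$-space $X$ is given, we fix $x_0\in X$ and denote by $P_O$, for
$O\subset X$, the projection onto $\ell_2\{g\in\Ga: gx_0\in O\}$. Thus
$gP_Og^{-1}=P_{gO}$.

\section{Boundaries and Powers tuples}\label{sec:boundary}
In this section, $X$ is a topologically free $\Ga$-boundary. Since a finite
boundary is a single point, $X$ and $\Ga$ are infinite, and by minimality $X$
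has no isolated points.

Let $U_\pm\subset X$ be non-empty open subsets. We call a tuple
$(s_\alpha)_{\alpha=1}^N$ in $\Ga$ an \emph{$\ve$-Powers tuple} for
$(U_+,U_-)$ if every $x\in X$ satisfies
\[
|\{\alpha: s_\alpha x\notin U_+\}|\le\ve N
\quad\text{and}\quad
|\{\alpha: s_\alpha^{-1}x\notin U_-\}|\le\ve N.
\]
Repetitions are allowed. The following is a two-sided form of the averaging
argument of Haagerup and Kennedy (\cite{haagerup2}, \cite{kennedy}). It gives
no bound on $N$.

\begin{lem}\label{lem:powers}
For all non-empty open subsets $U_\pm$ and every $\ve>0$, there is an
$\ve$-Powers tuple for $(U_+,U_-)$ whose length is a power of $2$.
\end{lem}
\begin{proof}
Take a continuous function $f\colon X\to[0,1]$ that is $1$ off $U_+$ and
vanishes at some point. As $X$ is a boundary, one has
$\inf_g\int f(gx)\,d\mu(x)=0$ for every probability measure $\mu$ on $X$. By
the Hahn--Banach theorem, some convex combination of the functions
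$f(g\,\cdot\,)$ has norm less than $\ve$, and its coefficients can be taken
dyadic. This gives a tuple $(g_i)_i$, of length a power of $2$, such that for
each $x$ the proportion of $i$ with $g_ix\notin U_+$ is at most $\ve$. Take
$(h_j)_j$ likewise for $U_-$. Then $(g_ih_j^{-1})_{i,j}$ is as required.
\end{proof}

\begin{lem}\label{lem:small}
For every finite subset $F\subset\Ga$ containing $1$ and every $r\in\IN$,
there are non-empty open subsets $O_1,\ldots,O_r$ of $X$ such that
\[
P_{O_i}aP_{O_j}=\delta_{i,j}\tau(a)P_{O_i}
\quad\text{and}\quad P_{O_i}a^*\delta_1=0
\]
for all $a\in F$ and all $i,j$.
\end{lem}
\begin{proof}
Take $x\in X$ with trivial stabilizer and $g_1,\ldots,g_{r+1}\in\Ga$ such that
the sets $Fg_i$ are mutually disjoint. The points $ag_ix$ are distinct, and
after discarding one index $i$ none of them is $x_0$. Choose neighborhoods
$O_i$ of $g_ix$ so small that the sets $aO_i$ are mutually disjoint and miss
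$x_0$.
\end{proof}

We say a subset of $X$ is \emph{compressible} if every non-empty open subset
contains a translate of it.

\begin{lem}\label{lem:trap}
Suppose that $X$ admits a locally axial net. Then there are disjoint,
compressible, non-empty open subsets $U_\pm$ and a finite subset
$S\subset\Ga$ such that $sU_+\subset U_+$ and $s^{-1}U_-\subset U_-$ for all
$s\in S$, and
\[
X=\bigcup_{s\in S}s^{-1}U_+=\bigcup_{s\in S}sU_-.
\]
\end{lem}
\begin{proof}
Lemma~\ref{lem:powers} with $\ve=1/5$ yields the following fact. For any
non-empty open sets $O,O'$ and any points $x_1,x_2,y_1,y_2$, there is
$c\in\Ga$ with $cx_1,cx_2\in O$ and $c^{-1}y_1,c^{-1}y_2\in O'$.

Let $(z_j)_j$, $z_\pm$, and $O_\pm$ be as in the definition. Take $c$ with
$cz_+\in O_+$ and $c^{-1}z_-\in O_-\setminus\{z_+\}$. The net $(z_jc)_j$ is
locally axial for the points $z_+$, $c^{-1}z_-$ and the sets $c^{-1}O_+$,
$O_-$. So we may assume that $z_\pm\in O_\pm$ and $z_+\neq z_-$. Let
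$U_\pm\subset O_\pm$ be disjoint open neighborhoods of $z_\pm$. They are
compressible, because $X$ is minimal.

For each $x\in X$, there is $c$ with $cx,cz_+\in U_+$ and
$c^{-1}x,c^{-1}z_-\in U_-$. By compactness, we obtain a finite subset
$C\subset\Ga$ such that $cz_+\in U_+$ and $c^{-1}z_-\in U_-$ for all $c\in C$
and $X=\bigcup_{c\in C}c^{-1}U_+=\bigcup_{c\in C}cU_-$. Pick a member $z$ of
the net that satisfies
\[
zU_+\subset U_+\cap\bigcap_{c\in C}c^{-1}U_+
\quad\text{and}\quad
z^{-1}U_-\subset U_-\cap\bigcap_{c\in C}cU_-,
\]
and put $S:=zCz$. Then $zczU_+\subset zU_+\subset U_+$ for all $c\in C$.
Given $x\in X$, there is $c\in C$ with $czx\in U_+$, and hence
$zczx\in U_+$. The assertions on $U_-$ follow in the same way.
\end{proof}

\section{Restricted isometries and thin projections}\label{sec:rip}
The next lemma is standard (cf.\ \cite{bddw}). We include the proof, since
the polynomial dependence on $q$ matters for Theorem~\ref{thm:local}.

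\begin{lem}\label{lem:rip}
There is $q_0$ with the following property. For all integers $q\geq q_0$ and
$D\geq1$, and for $N:=qD$, there is an isometry $W\colon\IC^D\to\IC^N$ such
that
\[
\|E(qWW^*-1)E\|\le 1/q
\]
for every diagonal projection $E\in\IM_N$ of rank at most $N/q^4$.
\end{lem}
\begin{proof}
We may assume that $m:=\lfloor N/q^4\rfloor\geq1$. Let $p$ be a uniformly
random orthogonal projection of rank $D$ on $\IR^N$. For a unit vector $\xi$
and $0<\delta<1$, Lemma~2.2 in \cite{dg} gives
\[
\IP\bigl(|\langle(qp-1)\xi,\xi\rangle|\geq\delta\bigr)
\le2\exp(-D\delta^2/12).
\]
There are $\binom{N}{m}\le(2eq^4)^m$ coordinate subspaces of dimension $m$.
The unit sphere of each has a $1/4$-net with at most $9^m$ points, and the
norm of a symmetric operator on the subspace is at most twice the maximal
modulus of its quadratic form on the net. We take $\delta=1/(2q)$. Since
$D\geq mq^3$, the probability that $\|E(qp-1)E\|>1/q$ for some $E$ is at most
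$2(18eq^4\exp(-q/48))^m$. This is less than $1$ for large $q$, independently
of $m$. Take $W$ with $WW^*=p$ for a good $p$.
\end{proof}

Given $q,D,N$, and $W$ as above, we write $W$ for $W\otimes1$ as well and
define
\[
\Phi\colon\IM_N\otimes\IB(\ell_2\Ga)\to\IM_D\otimes\IB(\ell_2\Ga),
\qquad\Phi(y):=q^{1/2}W^*yW.
\]
This is a $*$-preserving $\IB(\ell_2\Ga)$-bimodule map of norm $q^{1/2}$, and
it sends $\IM_N\otimes A$ into $\IM_D\otimes A$. We say a projection
$E\in\IM_N\otimes\IB(\ell_2\Ga)$ is \emph{thin} if it is the diagonal
projection of a subset of $\{1,\ldots,N\}\times\Ga$ that has at most $N/q^4$
points over each $g\in\Ga$.

\begin{lem}\label{lem:thin}
Let $E$ be a projection and $v$ be a partial isometry in
$\IM_N\otimes\IB(\ell_2\Ga)$.
\begin{enumerate}
\item If $E$ is thin, then $\|W^*EW\|\le2/q$.
\item If $vv^*$ is thin, then $\|\Phi(v)^*\Phi(v)-W^*v^*vW\|\le1/q$.
\item If $vv^*$ and $v^*v$ are thin, then $\|\Phi(v)\|\le2q^{-1/2}$.
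\end{enumerate}
\end{lem}
\begin{proof}
For a thin projection $E$, the operator $E(qWW^*-1)E$ is a direct sum over
$\Ga$ of operators as in Lemma~\ref{lem:rip}, so its norm is at most $1/q$.
Hence $\|EW\|^2=\|EWW^*E\|\le2/q$, which proves (1) and (3). The difference
in (2) equals $W^*v^*E(qWW^*-1)EvW$ for $E=vv^*$.
\end{proof}

We will apply this to pieces of a unitary
$\sigma=\sum_\alpha e_{\alpha\alpha}\otimes s_\alpha$ with $s_\alpha\in\Ga$.
Such a unitary normalizes the diagonal algebra. So, for diagonal projections
$E$ and $E'$, the operator $v:=E\sigma E'$ is a partial isometry with
\begin{equation}\label{eq:supports}
vv^*=E\cdot\sigma E'\sigma^*
\quad\text{and}\quad
v^*v=\sigma^*E\sigma\cdot E'.
\end{equation}
Each of these products is thin as soon as one of its two factors is.

\section{Proof of Theorem~\ref{thm:all}}
We recall Lemma~12 and Theorem~13 in \cite{ozawa}. The first goes back to
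work of Pimsner and of Shlyakhtenko. A $\Cs$-probability space is a unital
$\Cs$-algebra with a state whose GNS representation is faithful, and
$\cT$ stands for the Toeplitz algebra with its vacuum state.

\begin{thm}[\cite{ozawa}]\label{thm:ozawa}
Let $(C,\vp)$ be a $\Cs$-probability space.
\begin{enumerate}
\item The reduced free product $(C,\vp)*\cT$ is the universal $\Cs$-algebra
generated by a unital copy of $C$ and an isometry $T$, the generator of $\cT$,
subject to $T^*cT=\vp(c)$ for $c\in C$.
\item Let $(B,\psi)$ be a $\Cs$-probability space containing $(C,\vp)$. If an
isometry $T\in B^\cU$ satisfies $T+T^*\in C^\cU$ as well as $T^*cT=\vp(c)$
and $\psi^\cU(cTT^*c^*)=0$ for all $c\in C$, then $(C,\vp)$ is completely
selfless.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:isometry}
Let $X$ be a topologically free $\Ga$-boundary, $O\subset X$ be a non-empty
open subset, and $\ve>0$. Then there are a power $D$ of $2$ and
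$J\in\IM_D\otimes\IB(\ell_2\Ga)$ such that
\[
J=P_OJ,\qquad\|J^*J-1\|<\ve,\qquad\dist(J+J^*,\IM_D\otimes A)<\ve.
\]
\end{prop}
\begin{proof}
Let $q\geq q_0$ be a power of $2$. Choose $2q^4$ mutually disjoint non-empty
open subsets $U_{i,\pm}\subset O$, $1\le i\le q^4$, and for each $i$ a
$q^{-4}$-Powers tuple for $(U_{i,+},U_{i,-})$. By repeating entries, we
arrange that these tuples have a common length which is a power of $2$. Let
$(s_\alpha)_{\alpha=1}^N$ be their concatenation and $i(\alpha)$ be the index
of the tuple to which $\alpha$ belongs. Put $D:=N/q$ and
\[
\sigma:=\sum_\alpha e_{\alpha\alpha}\otimes s_\alpha,\qquad
E_\pm:=\sum_\alpha e_{\alpha\alpha}\otimes P_{U_{i(\alpha),\pm}}.
\]
The projections $E_\pm$ are thin, because the sets $U_{i,\pm}$ are disjoint.
The projections $\sigma^*E_+^\perp\sigma$ and $\sigma E_-^\perp\sigma^*$ are
thin by the definition of Powers tuples.

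Set $L_+:=\Phi(E_+\sigma)$ and $L_-:=\Phi(E_-\sigma^*)$. Then
$L_\pm=\sum_iP_{U_{i,\pm}}L_\pm$, and in particular $L_+^*L_-=0$. By
Lemma~\ref{lem:thin}~(1) and (2),
\[
\|L_+^*L_+-1\|\le1/q+\|W^*\sigma^*E_+^\perp\sigma W\|\le3/q,
\]
and the same bound holds for $L_-$. Moreover,
\[
\sigma-E_+\sigma-\sigma E_-=E_+^\perp\sigma E_-^\perp-E_+\sigma E_-.
\]
By \eqref{eq:supports}, Lemma~\ref{lem:thin}~(3) applies to both terms on the
right, and so $\|\Phi(\sigma)-L_+-L_-^*\|\le4q^{-1/2}$. Since
$\Phi(\sigma)\in\IM_D\otimes A$, the operator $J:=2^{-1/2}(L_++L_-)$ has the
required properties once $q$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
A selfless tracial $\Cs$-probability space is simple and monotracial and has
strict comparison by its trace (Theorem~3.1 in \cite{robert}). So each of (2)
and (3) implies (1). From now on, we assume (1) and fix a topologically free
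boundary $X$.

We prove (2). Put $(B,\psi):=(\CAR\otimes\IB(\ell_2\Ga),\tr\otimes\omega)$.
Let a finite subset $F\subset\Ga$ containing $1$, $k\in\IN$, and $\ve>0$ be
given. Let $u_1,\ldots,u_r$, $r=4^k$, be the tensor products of Pauli
matrices in $\IM_{2^k}\subset\CAR$. They are self-adjoint unitaries with
$r^{-1}\sum_iu_ibu_i=\tr(b)$ for $b\in\IM_{2^k}$. Take $O_1,\ldots,O_r$ from
Lemma~\ref{lem:small}, and take $J_i$ from Proposition~\ref{prop:isometry}
for $O_i$ and $\ve/r$. We regard $J_i$ as an element of $B$ by embedding its
matrix algebra unitally into the relative commutant of $\IM_{2^k}$ in $\CAR$.
Set
\[
T:=r^{-1/2}\sum_iu_iJ_i.
\]
For $a\in F$ and a contraction $b\in\IM_{2^k}$, the element
\[
T^*(b\otimes a)T=\tau(a)\,r^{-1}\sum_iu_ibu_i\,J_i^*J_i
\]
is within $\ve$ of $\tr(b)\tau(a)$. One has $\psi(cTT^*c^*)=0$ for
$c=b\otimes a$, because $P_{O_i}a^*\delta_1=0$. Finally,
$T+T^*=r^{-1/2}\sum_iu_i(J_i+J_i^*)$ is within $\ve$ of $\CAR\otimes A$.
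Letting $F\nearrow\Ga$, $k\to\infty$, and $\ve\to0$ along a sequence, we
obtain an isometry in $B^\cU$ to which Theorem~\ref{thm:ozawa}~(2) applies.
This proves (2).

Let $C$ be either $A$ or $\cZ\otimes A$, with its canonical trace $\tau$.
Since $\CAR\otimes\cZ\cong\CAR$ (\cite{js}), in both cases $\CAR\otimes C$
has strict comparison by its unique trace. Let $a$ and $b$ be positive
matrices over $C$ with $d_\tau(a)<d_\tau(b)$. Then $1\otimes a$ is Cuntz
subequivalent to $1\otimes b$. Hence for every $\ve>0$ there is $k$ such that
$2^k[(a-\ve)_+]\le2^k[b]$ in the Cuntz semigroup of $C$. It follows that
$d(a)\le d(b)$ for every normalized lower semicontinuous dimension function
$d$ on $C$. Comparing multiples of $[a]$ with multiples of $[1]$ in both
directions, we get $d=d_\tau$. Such dimension functions correspond
bijectively to normalized $2$-quasitraces (\cite{bh}), so $\tau$ is the only
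normalized $2$-quasitrace on $C$.

For a simple unital $\Cs$-algebra, almost unperforation of the Cuntz
semigroup is equivalent to strict comparison by $2$-quasitraces, and it
follows from $\cZ$-stability (\cite{rordam}). By Theorem~1.1 in
\cite{robert2}, an infinite-dimensional, simple, unital, and monotracial
$\Cs$-algebra with strict comparison by its trace is selfless. These facts
yield (3) and the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}
Turning a $D\times D$ matrix over $A$ into an element of $A$ will multiply
the error by $D^{1/2}$. Lemma~\ref{lem:trap} allows us to afford this. It
makes $D$ polynomial in $q$, and it makes the matrix triangular, so that the
error of its $k$-th power is the $k$-th power of the error.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $U_\pm$ and $S$ from Lemma~\ref{lem:trap}. Put $P_\pm:=P_{U_\pm}$ and
$n:=|S|\geq2$, and fix an integer $k>4n\log n$. For an integer $q\geq q_0$,
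put $t:=\lceil4n\log q\rceil$, $D:=n^t$, and $N:=qD$. Then
\begin{equation}\label{eq:size}
q^4\le D\le nq^{4n\log n}.
\end{equation}
The symbols $O(\,\cdot\,)$ and $o(1)$ below refer to $q\to\infty$.

Let $x\in X$. If $s_1,\ldots,s_t\in S$ and $s_t\cdots s_1x\notin U_+$, then
$s_j\cdots s_1x\notin U_+$ for every $j$, which leaves at most $n-1$ choices
for each successive letter. The same count applies to the inverses and $U_-$.
Since $(1-1/n)^t\le q^{-4}$, the words of length $t$ in $S$, each listed $q$
times, form a $q^{-4}$-Powers tuple $(w_\alpha)_{\alpha=1}^N$ for
$(U_+,U_-)$. Set $\sigma:=\sum_\alpha e_{\alpha\alpha}\otimes w_\alpha$ and
$Y:=\Phi(\sigma)\in\IM_D\otimes A$.

The projections $\sigma P_-^\perp\sigma^*$ and $\sigma^*P_+^\perp\sigma$ are
thin. We apply Lemma~\ref{lem:thin}~(2) to $\sigma P_-^\perp$ and
$\sigma^*P_+^\perp$, and Lemma~\ref{lem:thin}~(3) to
$P_+^\perp\sigma P_-^\perp$. This gives
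\begin{equation}\label{eq:Y}
\|P_-^\perp(Y^*Y-1)P_-^\perp\|\le1/q,\qquad
\|P_+^\perp(YY^*-1)P_+^\perp\|\le1/q,
\end{equation}
and $\|P_+^\perp YP_-^\perp\|\le2q^{-1/2}$. Since $w_\alpha U_+\subset U_+$
and $w_\alpha^{-1}U_-\subset U_-$, we also have
\begin{equation}\label{eq:triangular}
P_+^\perp Y=P_+^\perp YP_+^\perp
\quad\text{and}\quad
YP_-^\perp=P_-^\perp YP_-^\perp.
\end{equation}

Put $Z:=Y^k$. By \eqref{eq:Y} and \eqref{eq:triangular}, $Y$ maps the range
of $P_-^\perp$ into itself and changes squared norms there by a factor
between $1-1/q$ and $1+1/q$. The same is true for $Y^*$ on the range of
$P_+^\perp$. Hence
\begin{equation}\label{eq:Z}
\|P_-^\perp(Z^*Z-1)P_-^\perp\|=o(1),\qquad
\|P_+^\perp(ZZ^*-1)P_+^\perp\|=o(1).
\end{equation}
As $P_+$ and $P_-$ commute, \eqref{eq:triangular} implies
$P_+^\perp ZP_-^\perp=(P_+^\perp YP_-^\perp)^k$, whose norm is at most
$2^kq^{-k/2}$. As $P_-\le P_+^\perp$, one has
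\[
\|Y^{j+1}\|\le\|Y^jP_-^\perp\|\|Y\|+\|Y^j\|\|P_-Y\|
\le2^jq^{1/2}+2\|Y^j\|,
\]
and so $\|Z\|=O(q^{1/2})$. By \eqref{eq:size} and the choice of $k$, we
conclude that
\begin{equation}\label{eq:error}
D^{-1/2}\|Z\|+D^{1/2}\|P_+^\perp ZP_-^\perp\|=o(1).
\end{equation}

Now let $F\subset\Ga$ be a finite subset containing $1$, and take
$O_1,\ldots,O_{2D}$ from Lemma~\ref{lem:small}. By compressibility, there are
$g_{i,\pm}\in\Ga$ with $g_{i,+}U_+\subset O_i$ and
$g_{i,-}U_-\subset O_{D+i}$ for $1\le i\le D$. The rows
$G_\pm:=(g_{1,\pm},\ldots,g_{D,\pm})$ have norm $D^{1/2}$ and satisfy
\begin{equation}\label{eq:rows}
(G_\pm P_\pm)^*a(G_\pm P_\pm)=\tau(a)(1_D\otimes P_\pm),\qquad
(G_\mp P_\mp)^*a(G_\pm P_\pm)=0
\end{equation}
for $a\in F$. In particular, $G_\pm P_\pm$ are partial isometries. We define
$y:=D^{-1/2}G_+ZG_-^*\in A$ and
\[
L_+:=D^{-1/2}G_+P_+ZP_-^\perp G_-^*,\qquad
L_-:=D^{-1/2}G_-P_-Z^*P_+^\perp G_+^*
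\]
in $\IB(\ell_2\Ga)$. By \eqref{eq:error},
\[
\|y-L_+-L_-^*\|
=D^{-1/2}\|G_+(P_+ZP_-+P_+^\perp ZP_-^\perp)G_-^*\|=o(1).
\]
By \eqref{eq:Z}, \eqref{eq:error}, and \eqref{eq:rows},
\begin{align*}
L_+^*L_+&=D^{-1}G_-P_-^\perp Z^*P_+ZP_-^\perp G_-^*
=D^{-1}G_-P_-^\perp G_-^*+o(1)\\
&=1-D^{-1}\sum_iP_{g_{i,-}U_-}+o(1)=1+o(1)
\end{align*}
in norm, and likewise $L_-^*L_-=1+o(1)$. All these estimates are uniform in
$F$.

Thus $T:=2^{-1/2}(L_++L_-)$ satisfies $T+T^*=2^{-1/2}(y+y^*)+o(1)$ and, by
\eqref{eq:rows}, $T^*aT=\tau(a)+o(1)$ for $a\in F$. Also
$\omega(aTT^*a^*)=0$ for $a\in F$, because $T=\sum_iP_{O_i}T$. Letting
$q\to\infty$ and $F\nearrow\Ga$, we can apply Theorem~\ref{thm:ozawa}~(2) to
the inclusion $(A,\tau)\subset(\IB(\ell_2\Ga),\omega)$.
\end{proof}

\section{Rapid decay and commuting subgroups}\label{sec:rd}
In this section, $G$ is a finitely generated nonamenable group with the rapid
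decay property. This means that there are constants $C$ and $s$ such that
\begin{equation}\label{eq:rd}
\|x\|_{\Cs_\lambda(G)}\le Cr^s\|x\|_2
\end{equation}
for every $r\geq1$ and every $x\in\IC G$ supported in the ball $B_r$ of a
fixed word metric. If $K\le G$ is amenable, then the characteristic function
of $K\cap B_r$ has operator norm $|K\cap B_r|$. This gives the well-known
bound
\begin{equation}\label{eq:growth}
|K\cap B_r|\le C^2r^{2s}.
\end{equation}

\begin{lem}\label{lem:commuting}
If $\La_1,\ldots,\La_k$ are mutually commuting, finitely generated, and
nonamenable subgroups of $G$, then $k\le2s$.
\end{lem}
\begin{proof}
Let $b_i\in\IC\La_i$ be the sum of the elements of a finite symmetric
generating set of $\La_i$ that contains $1$. The group $\Inn(\La_i)$ is
infinite, because $\La_i$ is nonamenable. So the images of the powers of
$b_i$ in $\IC\Inn(\La_i)$ have strictly increasing supports and are linearly
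independent. Conjugation defines a homomorphism from $\La_1\cdots\La_k$ to
$\prod_i\Inn(\La_i)$ that maps $\La_i$ onto the $i$-th factor. Hence the
monomials $b_1^{j_1}\cdots b_k^{j_k}$, $0\le j_i<n$, span a space of
dimension $n^k$.

This space lies in a commutative $\Cs$-subalgebra of $\Cs_\lambda(G)$. Let
$(f_l)_l$ be an orthonormal basis of it with respect to $\tau$. Since
$\tau(\sum_l|f_l|^2)=n^k$, there is a character $\chi$ of that subalgebra
with $\sum_l|\chi(f_l)|^2\geq n^k$. Then
$f:=\sum_l\overline{\chi(f_l)}f_l$ satisfies
$\|f\|\geq\chi(f)=\|f\|_2^2\geq n^{k/2}\|f\|_2$. As $f$ is supported in a
ball of radius $O(n)$, the assertion follows from \eqref{eq:rd} by letting
$n\to\infty$.
\end{proof}

The next proposition says that two random elements rarely satisfy an equation
in which they are interlaced. It is essential that the bound does not depend
on the coefficients. For this reason we run the random walk on a commuting
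family of maximal size.

\begin{prop}\label{prop:crossing}
There are $c\geq1$ and symmetric probability measures $\nu_R$ on $B_{cR}$,
$R\in\IN$, with the following property. If $R$ is large enough and $g,h$ are
independent with law $\nu_R$, then
\[
\IP(gu_1hu_2g^{-1}u_3h^{-1}u_4=1)\le\exp(-R^{1/2})
\]
for all $u_1,u_2,u_3,u_4\in G$.
\end{prop}
\begin{proof}
Take $\La_1,\ldots,\La_k$ as in Lemma~\ref{lem:commuting} with $k\geq1$ as
large as possible. Let $\mu_i$ be the uniform measure on a finite symmetric
generating set of $\La_i$. By Kesten's theorem,
$\rho:=\max_i\|\lambda(\mu_i)\|<1$. Put $\nu_R:=\mu_1^{*R}*\cdots*\mu_k^{*R}$.
The factors commute, so $\nu_R$ is symmetric.

We claim that if a subgroup $K\le G$ has amenable intersection with some
$\La_i$, then
\begin{equation}\label{eq:coset}
\nu_R(xK)\le\rho^R\quad\text{and}\quad\nu_R(Kx)\le\rho^R
\qquad\text{for all }x\in G.
\end{equation}
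Indeed, the representation of $\La_i$ on $\ell_2(\La_i/(K\cap\La_i))$ is
weakly contained in the regular one, so every left coset of $K\cap\La_i$ has
$\mu_i^{*R}$-measure at most $\rho^R$. A left coset of $K$ meets $\La_i$ in
at most one such coset. Since $\nu_R$ is a convex combination of left
translates of $\mu_i^{*R}$, the first inequality follows. The second follows
by symmetry.

Fix $u_1,\ldots,u_4$. Let $\Omega\subset G\times G$ be the set of solutions
$(g,h)$ of the equation, and put $\beta:=(\nu_R\times\nu_R)(\Omega)$. Let
$t:=\lceil R^{1/3}\rceil$ and let $g,h_0,\ldots,h_t$ be independent with law
$\nu_R$. Conditioning on $g$ and using Jensen's inequality, we get
\begin{equation}\label{eq:jensen}
\beta^{t+1}\le\IP\bigl((g,h_j)\in\Omega\text{ for all }j\bigr).
\end{equation}
Put $v_j:=h_jh_0^{-1}$ and $K_j:=\langle v_1,\ldots,v_j\rangle$, with
$K_0=\{1\}$.

Suppose first that $K_t$ is amenable. If $v_j\notin K_{j-1}$ for all $j$,
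then the $2^t$ products $v_1^{e_1}\cdots v_t^{e_t}$, $e_j\in\{0,1\}$, are
distinct elements of $K_t\cap B_{2ctR}$. This contradicts \eqref{eq:growth}
once $R$ exceeds a bound that depends only on $C$, $s$, and $c$. So there is
$j$ for which $K_{j-1}$ is amenable and $h_j\in K_{j-1}h_0$. Conditioning on
$h_0,\ldots,h_{j-1}$ and using \eqref{eq:coset}, we see that
$\IP(K_t\text{ is amenable})\le t\rho^R$.

Next, fix $h_0,\ldots,h_t$ for which $K_t$ is nonamenable, and let $K$ be the
centralizer of $u_1K_tu_1^{-1}$ in $G$. If every $K\cap\La_i$ were
nonamenable, then finitely generated nonamenable subgroups of these, together
with $u_1K_tu_1^{-1}$, would contradict the maximality of $k$. So
\eqref{eq:coset} applies to $K$. If $(g,h_j)$ and $(g',h_j)$ belong to
$\Omega$ for all $j$, then $g^{-1}g'$ commutes with every $u_1h_ju_2$. It
therefore commutes with $(u_1h_ju_2)(u_1h_0u_2)^{-1}=u_1v_ju_1^{-1}$, that
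is, $g^{-1}g'\in K$. Thus the event in \eqref{eq:jensen} confines $g$ to one
left coset of $K$, and its conditional probability is at most $\rho^R$.

Altogether $\beta^{t+1}\le(t+1)\rho^R$. Hence
$\beta\le2\rho^{R/(t+1)}\le\exp(-R^{1/2})$ for large $R$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rd}}
Let $l_g$, $g\in\Ga$, be the creation operators on the full Fock space $\cF$
over $\ell_2\Ga$, and let $\omega_0$ be the vacuum state. For a finitely
supported probability measure $m$ on $\Ga$, we define
\[
T_m:=\sum_gm(g)^{1/2}\,l_g\otimes g\in\IB(\cF)\otimes A
\quad\text{and}\quad S_m:=T_m+T_m^*.
\]
We identify $A$ with $1\otimes A$. Then $T_m$ is an isometry, and
\begin{equation}\label{eq:covariance}
T_m^*aT_m=\sum_gm(g)\,g^{-1}ag\qquad\text{for }a\in A.
\end{equation}
By a \emph{polynomial}, we mean a linear combination of monomials
$a_0\mathbf{x}a_1\cdots\mathbf{x}a_n$, where $a_i\in\Ga$ and $\mathbf{x}$ is
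a self-adjoint variable.

\begin{prop}\label{prop:gaussian}
Assume that $\Ga$ is nonamenable and that its finitely generated subgroups
have the rapid decay property. Let $\mu$ be a finitely supported probability
measure on $\Ga$, $\cP$ be a finite set of polynomials, and $\ve>0$. Then
there are a finitely supported probability measure $\mu'$ and a self-adjoint
element $y\in\IC\Ga$ such that
\[
\|f(y)\|\le\|f(S_{\mu*\mu'})\|+\ve\qquad\text{for all }f\in\cP.
\]
\end{prop}
\begin{proof}
Take a finitely generated nonamenable subgroup $G$ that contains the support
of $\mu$ and all group elements occurring in $\cP$. Let $\nu_R$ be as in
Proposition~\ref{prop:crossing}, and put $\mu':=\nu_R*\check\mu$, where
$\check\mu(g):=\mu(g^{-1})$. The measure $m:=\mu*\mu'$ is symmetric. With
independent standard complex Gaussian variables $\gamma_g$, we set
\[
y:=2^{-1/2}\sum_gm(g)^{1/2}(\gamma_g\,g+\bar\gamma_g\,g^{-1}).
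\]
Then $\IE[y\otimes y]=\sum_gm(g)\,g\otimes g^{-1}$.

Let $a_0,\ldots,a_n\in G$. For a pair partition $\pi$ of $\{1,\ldots,n\}$, we
define random elements $g_1,\ldots,g_n$ as follows. Independently for each
pair $\{i<i'\}$ of $\pi$, choose $g_i$ with law $m$ and put
$g_{i'}:=g_i^{-1}$. Let $w(\pi):=\IP(a_0g_1a_1\cdots g_na_n=1)$. Wick's
formula and its free counterpart read
\begin{align*}
\IE\,\tau(a_0ya_1\cdots ya_n)&=\sum_\pi w(\pi),\\
(\omega_0\otimes\tau)(a_0S_ma_1\cdots S_ma_n)
&=\sum_{\pi\text{ non-crossing}}w(\pi).
\end{align*}
Suppose that $\pi$ has pairs $\{i,i'\}$ and $\{j,j'\}$ with $i<j<i'<j'$.
Write each of $g_i$ and $g_j$ as a product of independent factors with laws
$\mu$, $\nu_R$, and $\check\mu$, and condition on everything except the two
middle factors. After a conjugation, the equation that defines $w(\pi)$ has
the form treated in Proposition~\ref{prop:crossing}. Hence
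$w(\pi)\le\exp(-R^{1/2})$ for every crossing $\pi$, and the two moments
differ by at most $n^{n/2}\exp(-R^{1/2})$.

Choose $d,M\geq1$ such that each $f\in\cP$ has degree at most $d$ and the
moduli of its coefficients add up to at most $M$. Put
$p:=\lceil R^{1/4}\rceil$. Expanding $(f^*f)^{2p}$ into monomials, we obtain
\[
\IE\,\tau(|f(y)|^{4p})
\le\|f(S_m)\|^{4p}+M^{4p}(4pd)^{2pd}\exp(-R^{1/2}).
\]
The element $(f(y)^*f(y))^p$ is supported in $B_{c'pR}$ for a constant $c'$
independent of $R$. So \eqref{eq:rd} gives
\[
\|f(y)\|^{4p}=\|(f(y)^*f(y))^p\|^2\le C^2(c'pR)^{2s}\,\tau(|f(y)|^{4p}).
\]
As $R\to\infty$, the $4p$-th root of $C^2(c'pR)^{2s}$ tends to $1$, and that
of $M^{4p}(4pd)^{2pd}\exp(-R^{1/2})$ tends to $0$. Since
$\|f(S_m)\|\le2^dM$, it follows that
\[
(\IE\|f(y)\|^{4p})^{1/(4p)}\le\|f(S_m)\|+\ve/2
\]
for large $R$. By Markov's inequality,
\[
\IP\bigl(\|f(y)\|>\|f(S_m)\|+\ve\bigr)
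\le\Bigl(\frac{2^dM+\ve/2}{2^dM+\ve}\Bigr)^{4p}\to0.
\]
Thus, for large $R$, some realization of $y$ works for all $f\in\cP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rd}]
Being nontrivial and $\Cs$-simple, $\Ga$ is nonamenable and has a
topologically free boundary. Let $F_j\ni1$ be finite subsets that increase to
$\Ga$. Let $\cP_j\ni\mathbf{x}$ be finite sets that increase to the set of
all polynomials with scalar coefficients in $\mathbb{Q}+i\mathbb{Q}$.

Fix $j$. By Lemma~\ref{lem:small}, there is a non-empty open subset $O$ with
$P_OaP_O=0$ for $a\in F_j\setminus\{1\}$. Let $\mu_j$ be the law of a
uniformly chosen entry of a $j^{-2}$-Powers tuple for $(O,O)$. Then
$\sum_g\mu_j(g)g^{-1}P_O^\perp g\le j^{-2}$. Writing
$a=P_O^\perp a+P_OaP_O^\perp$ and using the Cauchy--Schwarz inequality, we
get
\[
\Bigl\|\sum_g\mu_j(g)\,g^{-1}ag\Bigr\|\le2/j
\qquad\text{for }a\in F_j\setminus\{1\}.
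\]
Proposition~\ref{prop:gaussian} for $\mu_j$, $\cP_j$, and $1/j$ provides a
measure $m_j=\mu_j*\mu_j'$ and a self-adjoint element $y_j\in\IC\Ga$, with
$\|y_j\|\le3$. The last inequality remains true for $m_j$ in place of
$\mu_j$, since the new sum is an average of conjugates of the old one.

By \eqref{eq:covariance}, the isometry
$T:=[T_{m_j}]_j\in(\IB(\cF)\otimes A)^\cU$ therefore satisfies
$T^*aT=\tau(a)$ for all $a\in A$. Let $S\in(A,\tau)*\cT$ be the sum of the
generator of $\cT$ and its adjoint, a semicircular element free from $A$. By
Theorem~\ref{thm:ozawa}~(1),
\[
\lim_{j\to\cU}\|f(y_j)\|\le\lim_{j\to\cU}\|f(S_{m_j})\|
=\|f(T+T^*)\|\le\|f(S)\|
\]
for all $f\in\bigcup_j\cP_j$, and by continuity for all polynomials $f$.
Hence there is a $*$-homomorphism $\Cs(A,S)\to A^\cU$ that is diagonal on $A$
and sends $S$ to $[y_j]_j$.

The algebra $\Cs(1,S)\cong C([-2,2])$ contains a Haar unitary, which together
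with $A$ generates a copy of $\Cs_\lambda(\Ga*\IZ)$. The latter is simple and
has a unique tracial state (\cite{ps}). So the restriction of our
homomorphism to it is injective and trace-preserving, and $\Ga$ is
$\Cs$-selfless.
\end{proof}

\end{document}
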